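\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\bb}{\mathbb}
\newcommand{\ovl}{\overline}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Finiteness of an Isogeny Class via the Schwarz Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Building on work of Xie and Yang, Yap recently deduced the finiteness of isogeny classes of abelian varieties over number fields from the case of finite fields, using non-archimedean equidistribution. We give a direct proof that needs neither finite fields nor an equidistribution theorem. The special fiber is replaced by the real torus $A(\bb{C})$, and the arithmetic comes down to one determinant, which we estimate with the Schwarz lemma and the product formula.
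\end{abstract}

\maketitle

\section{Introduction}
Xie and Yang \cite{XY26} recently discovered that Yuan's non-archimedean equidistribution theorem \cite{Yua08} carries Tate's theorem on homomorphisms of abelian varieties from finite fields to number fields. Yap \cite{Yap26} then used their method to reprove the following theorem of Faltings \cite{Fal83} (see also \cite{Zar85}). The purpose of this note is to give an elementary proof of it.

\begin{theorem} \label{Main}
Let $A$ be an abelian variety over a number field $K$. The abelian varieties over $K$ that are $K$-isogenous to $A$ fall into finitely many $K$-isomorphism classes.
\end{theorem}

By the arguments of \cite{Fal83}, Theorem \ref{Main} leads to the conjectures of Shafarevich and Mordell. Faltings proved it by studying his height under isogenies, and Masser and W\"ustholz \cite{MW93} found a quantitative approach through transcendence theory. The proof in \cite{Yap26} reduces $A$ at two finite places. It uses Yuan's theorem, the Manin--Mumford conjecture, the finiteness of abelian varieties of given dimension over a finite field, and a theorem of R\'emond \cite{Rem17}. Yap points out that the first two can be replaced by Looper's Arakelov--Green functions, as in \cite[Section 8]{LY26}. The appendix to \cite{XY26}, joint with Yap, gives an ultraproduct variant of the Xie--Yang method.

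We use none of these results. Besides basic facts on heights and abelian varieties, we need Hilbert polynomials, the Schwarz lemma, the double centralizer theorem and the Jordan--Zassenhaus theorem.

Fix an embedding $\ovl{K} \subseteq \bb{C}$ and put $\Gamma = \Gal(\ovl{K}/K)$. By a \emph{character} of an abelian variety $Y$ we mean a continuous homomorphism $Y(\bb{C}) \to \bb{R}/\bb{Z}$. Our starting point is that every finite subgroup of $A(\bb{C})$ is cut out by characters. This trivial fact does the work of the finiteness theorem over finite fields, and it treats all primes at once. We combine it with the following statement.

\begin{proposition} \label{Character}
Let $Y$ be an abelian variety over $K$ and let $T \subseteq Y(\ovl{K})$ be a $\Gamma$-stable, Zariski dense set of torsion points. Then a character of $Y$ that vanishes on $T$ is zero.
\end{proposition}

This is a weak consequence of the equidistribution theorem of Szpiro, Ullmo and Zhang \cite{SUZ97}, but we prove it from scratch. The idea is to embed $Y$ by $y \mapsto (y,Ny)$. If $g = \dim Y$, the degree grows like $N^{2g}$, while the heights of torsion points stay bounded. The kernel of a non-zero character, however, is covered by only $O(N^{2g-1})$ balls of radius about $1/N$. Hence many polynomials are very small on the whole kernel, and this contradicts the product formula.

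Here is how Theorem \ref{Main} follows when $\End_K(A) = \bb{Z}$. Let $\chi_1,\ldots,\chi_n$ be a basis of the characters of $A$, and consider the character $G(x_1,\ldots,x_n) = \sum \chi_i(x_i)$ of $A^n$. Its kernel contains no non-zero abelian subvariety defined over $K$. Proposition \ref{Character} then shows that the torsion points whose conjugates all lie in $\ker G$ form a finite group, say of order $m$. Let $H$ be a finite $\Gamma$-stable subgroup of $A$. If $\sum a_i\chi_i$ vanishes on $H$ and $x \in H$, then $(a_1x,\ldots,a_nx)$ lies in this finite group, so $ma_iH = 0$. Let $b$ be the greatest common divisor of all the $a_i$ that occur. Then $A[b] \subseteq H \subseteq A[mb]$, so $A/H$ is isomorphic to the quotient of $A$ by one of the finitely many subgroups of $A[m]$.

Several ideas are borrowed. The map $G$ adapts the diagonal trick of \cite{XY26}, and the group of torsion points with all conjugates in its kernel is modelled on \cite[Section 2]{Yap26}. Xie and Yang also have an archimedean example \cite[Theorem 3.1]{XY26}, in which \cite{SUZ97} is used to algebraize a Galois-equivariant map that is assumed to be defined on Betti cohomology. Our determinant is an interpolation determinant in the style of Bombieri--Pila \cite{BP89} and Laurent \cite{Lau91}, and determinants of sections also underlie Looper's functions \cite{Loo24}. The map $y \mapsto (y,Ny)$ is the stretched embedding familiar from work of Philippon and David, see \cite{DP98}. Concluding with the Jordan--Zassenhaus theorem is standard in this subject. What we add is the use of characters to control all the subgroups $H$ at once (Proposition \ref{Stable}), and the short proof of Proposition \ref{Character}.

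\medskip
\textbf{AI Disclosure:} The argument and the text of this note were produced by an AI model.

\section{Finiteness of Isogeny Classes}
We begin with Proposition \ref{Character}. Let $Y$ be an abelian variety over $K$ of dimension $g \geq 1$, and let $S \subseteq Y(\bb{C})$ be the kernel of a non-zero character. Embed $Y$ in $\bb{P}^r$ over $K$ by a symmetric very ample line bundle $L$, with coordinates $X_0,\ldots,X_r$. We write $\|\cdot\|$ for the maximum norm and $h$ for the absolute logarithmic Weil height defined by this norm. Fix a uniformization $\bb{C}^g \to Y(\bb{C})$, through which $\bb{C}^g$ acts on $Y(\bb{C})$ by translation, and let $B(\delta) \subseteq \bb{C}^g$ be the open Euclidean ball of radius $\delta$ about $0$. There are constants $c_1,c_2 > 0$ and $0 < \rho \leq 1$ with the following properties.
\begin{enumerate}[(a)]
\item For $0 < \delta \leq 1$, the set $S$ is covered by at most $c_1\delta^{1-2g}$ balls $y + B(\delta)$. Indeed, $S$ is a finite union of translates of a real subtorus of dimension $2g-1$.
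\item Every torsion point of $Y$ has height at most $c_2$. Indeed, $h$ differs by a bounded amount from the N\'eron--Tate height, which vanishes on torsion points.
\item On each ball $y + B(\rho)$ there is a coordinate $X_i$ with $\max_j |X_j| < 2|X_i|$ throughout the ball. Indeed, these inequalities define an open cover of the compact space $Y(\bb{C})$, and Lebesgue's number lemma applies.
\end{enumerate}

For $N \geq 1$, let $\iota_N$ be the embedding of $Y$ given by $y \mapsto (y,Ny)$ followed by the Segre map, so that its coordinates are the $X_i(y)X_j(Ny)$. It is defined over $K$. Since $\iota_N^*\mathcal{O}(1) \simeq L^{\otimes(1+N^2)}$, its image has degree $D \geq N^{2g}$. We write $d = d(N,t)$ for the dimension of the space of forms of degree $t$ modulo those vanishing on $\iota_N(Y)$. For fixed $N$, the Hilbert polynomial gives
\begin{equation} \label{Hilbert}
d \sim D\,t^g/g! \qquad (t \to \infty).
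\end{equation}

\begin{proposition} \label{Determinant}
Let $0 < \eps < 1/4$. There is an $N \geq 1$ such that the following holds for all large $t$. If $M_1,\ldots,M_d$ are monomials of degree $t$, and $\xi_1,\ldots,\xi_d$ are coordinate vectors of points of $\iota_N(S)$ with $\|\xi_j\| = 1$, then
$$|\det(M_i(\xi_j))| \leq d^d (4\eps)^{td/2}.$$
\end{proposition}

\begin{proof}
By (a), we can cover $S$ by balls $y_k + B(\eps\rho/N)$, $1 \leq k \leq J$, where $J \leq c_1(N/(\eps\rho))^{2g-1}$. As $D \geq N^{2g}$, we may fix $N$ so large that $J \leq D/3$. Applying (c) at $y_k$ and at $Ny_k$, we find a coordinate $Z_k$ of $\iota_N$ such that every coordinate $Z$ of $\iota_N$ satisfies $|Z| < 4|Z_k|$ on the larger ball $y_k + B(\rho/N)$.

For $a \in \bb{C}^d$, put $P_a = \sum a_iM_i$ and $\|a\|_1 = \sum |a_i|$. The functions
$$f_{a,k}(z) = (P_a/Z_k^t)(\iota_N(y_k + z))$$
are holomorphic on $B(\rho/N)$ and bounded there by $4^t\|a\|_1$. Let $W \subseteq \bb{C}^d$ consist of those $a$ for which every $f_{a,k}$ vanishes to order at least $t$ at $0$. This imposes $J\binom{t+g-1}{g} \sim J\,t^g/g!$ linear conditions, so $\dim W \geq d/2$ for large $t$ by \eqref{Hilbert}.

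For $a \in W$, the Schwarz lemma on each complex line through $0$ gives $|f_{a,k}| \leq (4\eps)^t\|a\|_1$ on $B(\eps\rho/N)$. The small balls cover $S$ and $|Z_k(\xi_j)| \leq 1$, so
$$|P_a(\xi_j)| \leq (4\eps)^t\|a\|_1 \qquad (a \in W,\ 1 \leq j \leq d).$$
For arbitrary $a$ we have $|P_a(\xi_j)| \leq \|a\|_1$. Thus, for the Euclidean norm, the linear map $a \mapsto (P_a(\xi_j))_j$ has norm at most $d$ on $\bb{C}^d$ and at most $d(4\eps)^t$ on $W$. Extend an orthonormal basis of $W$ to one of $\bb{C}^d$. Hadamard's inequality, applied to the images of these vectors, gives the bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Character}]
Suppose that $T$ lies in the kernel $S$ of a non-zero character, and keep the notation above. Let $0 < \eps < 1/4$, take $N$ from Proposition \ref{Determinant}, and let $t$ be large. Choose monomials $M_1,\ldots,M_d$ of degree $t$ that are linearly independent on $\iota_N(Y)$. Since $T$ is Zariski dense, no non-trivial linear combination of them vanishes on $\iota_N(T)$. So there are $x_1,\ldots,x_d \in T$, and coordinate vectors $\xi_j$ of $\iota_N(x_j)$ with entries in a finite extension $F \subseteq \ovl{K}$ of $K$, such that
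$$\Delta = \det(M_i(\xi_j)) \neq 0.$$
For each place $p \leq \infty$ of $\bb{Q}$ and each embedding $\sigma: F \to \bb{C}_p$, where $\bb{C}_\infty = \bb{C}$, put
$$\Delta_\sigma = \frac{|\sigma\Delta|}{\prod_j \|\sigma\xi_j\|^t}.$$
By (b) we have $h(\iota_N(x_j)) = h(x_j) + h(Nx_j) \leq 2c_2$. The product formula therefore gives
\begin{equation} \label{Lower}
\frac{1}{[F:\bb{Q}]} \sum_{p,\sigma} \log \Delta_\sigma = -t\sum_{j=1}^d h(\iota_N(x_j)) \geq -2c_2td.
\end{equation}

On the other hand, $\Delta_\sigma$ is the absolute value of the determinant obtained by rescaling each $\sigma\xi_j$ to have norm $1$, and the entries of that determinant have absolute value at most $1$. Hence $\Delta_\sigma \leq 1$ if $p < \infty$, and $\Delta_\sigma \leq d^d$ if $p = \infty$. Among the $[F:\bb{Q}]$ complex embeddings, $[F:K]$ are restrictions of elements of $\Gamma$. For these, $\sigma\xi_j$ represents $\iota_N(\sigma x_j)$ with $\sigma x_j \in T \subseteq S$, so $\Delta_\sigma \leq d^d(4\eps)^{td/2}$ by Proposition \ref{Determinant}. Substituting in \eqref{Lower} and dividing by $td$, we get
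$$-2c_2 \leq \frac{\log d}{t} + \frac{\log(4\eps)}{2[K:\bb{Q}]}.$$
Letting $t \to \infty$ and using \eqref{Hilbert}, we find $\log(4\eps) \geq -4c_2[K:\bb{Q}]$. Since $c_2$ does not depend on $\eps$, this is false for small $\eps$.
\end{proof}

We turn to the abelian variety $A$ of Theorem \ref{Main}. Put $\Lambda = H_1(A(\bb{C}),\bb{Z})$ and $V = \Lambda \otimes \bb{Q}$. Then $A(\bb{C}) = (\Lambda \otimes \bb{R})/\Lambda$, with torsion subgroup $V/\Lambda$, and $\End_K(A)$ acts faithfully on $\Lambda$. Let
$$R = \{\varphi \in \End_{\bb{Z}}(\Lambda) \mid \varphi u = u\varphi \text{ for all } u \in \End_K(A)\}.$$
The ring $R$ acts on $A(\bb{C})$ by continuous endomorphisms, which need not be holomorphic. We show that it nearly preserves the kernel of every $K$-isogeny.

\begin{proposition} \label{Stable}
There is an integer $m \geq 1$ such that $m\varphi(H) \subseteq H$ for every $\varphi \in R$ and every finite $\Gamma$-stable subgroup $H \subseteq A(\ovl{K})$.
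\end{proposition}

\begin{proof}
Let $\chi_1,\ldots,\chi_n$ be a $\bb{Z}$-basis of the group of characters of $A$, where $n = 2\dim A$, and define a character of $A^n$ by
$$G(x_1,\ldots,x_n) = \chi_1(x_1) + \cdots + \chi_n(x_n).$$
Let $T$ be the group of torsion points $y$ of $A^n$ with $G(\sigma y) = 0$ for all $\sigma \in \Gamma$. It is $\Gamma$-stable, so its Zariski closure is an algebraic subgroup defined over $K$. Let $Y$ be the identity component of this closure and $m$ the number of its geometric components. Multiplication by $m$ maps the closure onto $Y$, so $mT$ is a $\Gamma$-stable, Zariski dense set of torsion points of $Y$. By Proposition \ref{Character}, $G$ vanishes on $Y(\bb{C})$.

By Poincar\'e's reducibility theorem over $K$ \cite[Proposition 12.1]{Mil86}, the abelian subvariety $Y$ is the image of a $K$-endomorphism of $A^n$. Such an endomorphism is a matrix with entries in $\End_K(A)$, so it commutes with the diagonal action of $R$. Hence $R$ preserves $Y(\bb{C})$.

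Now let $x \in H$ and $\varphi \in R$, and let $\chi = \sum a_i\chi_i$ be any character of $A$ vanishing on $H$. The point $y = (a_1x,\ldots,a_nx)$ lies in $T$, because $G(\sigma y) = \chi(\sigma x) = 0$ for all $\sigma \in \Gamma$. Thus $my$ lies in $Y(\bb{C})$, and so does $\varphi(my)$. It follows that
$$\chi(m\varphi(x)) = G(\varphi(my)) = 0.$$
The characters of the real torus $A(\bb{C})/H$ separate its points, so $m\varphi(x) \in H$.
\end{proof}

It remains to count lattices, by which we mean finitely generated subgroups that span $V$. The algebra $E = \End_K(A) \otimes \bb{Q}$ is semisimple, again by Poincar\'e's theorem. By the double centralizer theorem, $R \otimes \bb{Q} = \End_E(V)$ is semisimple and its centralizer in $\End_{\bb{Q}}(V)$ is $E$. The Jordan--Zassenhaus theorem \cite[Theorem 26.4]{Rei75} states that an order in a finite-dimensional semisimple $\bb{Q}$-algebra has, up to isomorphism, only finitely many modules that are $\bb{Z}$-free of a given finite rank. An $R$-isomorphism between two $R$-stable lattices extends to an automorphism of $V$ commuting with $R$, that is, to an element of $E^\times$. So the $R$-stable lattices in $V$ form finitely many $E^\times$-orbits. Let $\Omega_1,\ldots,\Omega_s$ be representatives.

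\begin{proof}[Proof of Theorem \ref{Main}]
Every abelian variety $K$-isogenous to $A$ is $K$-isomorphic to $A/H$ for some finite $\Gamma$-stable subgroup $H$. Write $H = \Lambda_H/\Lambda$ with $\Lambda_H$ a lattice in $V$, and let $\Omega = R\Lambda_H$ be the $R$-stable lattice that it generates. Proposition \ref{Stable} gives $m\Omega \subseteq \Lambda_H \subseteq \Omega$. Hence, for some $e \in E^\times$ and some $i$,
$$m\Omega_i \subseteq e\Lambda_H \subseteq \Omega_i.$$
Each $\Omega_i/m\Omega_i$ is finite, so the lattices $\Lambda_H$ lie in finitely many $E^\times$-orbits.

Finally, the orbit of $\Lambda_H$ determines $A/H$ up to $K$-isomorphism. Suppose that $\Lambda_{H'} = e\Lambda_H$ with $e \in E^\times$, and write $e = u/b$ with $u \in \End_K(A)$ an isogeny and $b$ a positive integer. The two $K$-isogenies
$$A \xrightarrow{\ b\ } A \longrightarrow A/H \qquad \text{and} \qquad A \xrightarrow{\ u\ } A \longrightarrow A/H'$$
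have the same kernel, namely $b^{-1}\Lambda_H/\Lambda = u^{-1}\Lambda_{H'}/\Lambda$. Therefore $A/H$ and $A/H'$ are isomorphic over $K$.
\end{proof}

\end{document}
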